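# A Unitarity Bound for Charged Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mack's lower bounds on CFT operator dimensions depend on the Lorentz spin of an operator, but not on its global charges. We show that in a unitary four-dimensional CFT with a conserved current, every operator of charge $Q$ has dimension $d\ge c_\epsilon|Q|^{1-\epsilon}$, for every $\epsilon>0$. The current is assumed to be local and to obey polynomial energy bounds. No supersymmetry, Lagrangian, stress tensor or large charge effective theory is needed. The free scalar shows that the exponent cannot exceed one. The bound comes from positivity of the absorptive part for forward scattering of a source off the charged state.

## 1. Introduction

A gauge invariant primary operator of a unitary 4d CFT, other than the identity, with Lorentz spins $(j_1,j_2)$, has dimension [1]

$$d\ge j_1+j_2+2-\delta_{j_1j_2,0}. \tag{1.1}$$

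Grinstein, Intriligator and Rothstein [2] obtained these conditions from the optical theorem, by coupling the operator to a source and scattering the source in the vacuum. Later work has sharpened the dependence on spin, using the averaged null energy condition [3,4] and causality in plane wave backgrounds [5].

Global charges do not enter (1.1). They do enter the Sugawara bound in $D=2$ spacetime dimensions, and the superconformal bound $d\ge\frac32|R|$ in $D=4$ [6]. In both cases the charge belongs to an algebra that also contains the dilatation operator. An ordinary flavor charge in $D=4$ commutes with the conformal algebra, so representation theory says nothing about it.

What is known about the lowest dimension $d(Q)$ at large charge comes mostly from effective theories. In $D=4$ a superfluid gives $d\sim |Q|^{4/3}$ [7], and a moduli space gives $d\sim|Q|$ [8]. The large charge bootstrap [9] assumes a smooth large $Q$ expansion, and numerical bounds on current OPE coefficients [10] concern light operators. It has been conjectured that $4/3$ and $1$ are the only possible exponents (see [11]). The convexity conjecture of [12] would imply at least linear growth along multiples of some charge. However, phases with other asymptotics had not been excluded, as noted recently in [13].

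We show here, under the assumptions listed in section 2, that for every $\epsilon>0$ there is a $c_\epsilon>0$ such that **every operator of charge $Q$, with any spin, obeys**

$$d\ \ge\ c_\epsilon\,|Q|^{1-\epsilon}. \tag{1.2}$$

The constant depends on the theory and on $\epsilon$, but not on the operator. For fixed spins, (1.2) is stronger than (1.1) at all sufficiently large charges, by an unbounded factor. It excludes every exponent below one, whether or not the theory has a moduli space. We know of no earlier bound of this kind for a general CFT in $D>2$.

The idea is to repeat the scattering argument of [2] with the vacuum replaced by the lightest state of charge $Q$. A source coupled to the current can be absorbed by making this state recoil. The Ward identity fixes the strength of that process to be of order $Q^2/d$. A sum rule bounds the same absorption from above, and most of our work goes into showing that the upper bound is of order $d^{1+\epsilon}$.

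Comparing one mode with a sum rule goes back to Feynman's treatment of helium [14]. Trading the square of an operator for a local commutator, using positivity of the energy, is the method of [15]. The estimates of sections 4 and 5 are, as far as we know, new.

## 2. The current and the charged state

### 2.1. Assumptions

We work on the unit cylinder $\mathbb R\times S^3$, with points $\xi=(t,x)$, where $x$ is a unit vector in $\mathbb R^4$. The Hamiltonian $H$ measures scaling dimensions. Let $\theta(x,y)$ be the distance on $S^3$, fix a point $o\in S^3$, and define the diamonds

$$O_r=\{(t,x):\ |t|+\theta(x,o)<r\}.$$

Minkowski coordinates around $(0,o)$ are given by $T\pm|\vec X|=2\tan\frac12(t\pm\theta(x,o))$. The Minkowski energy is denoted $P_0$. We assume the following.

**(A) Unitarity.** The Hilbert space, including all charge sectors, carries a positive energy representation of the conformal group. The spectrum of $H$ is discrete and the vacuum $\Omega$ is unique. There is a hermitian conserved primary current $J^\mu$, whose charge $Q=\int J^0$ commutes with $J^\mu$ and with the conformal group. The smeared fields and the conformal generators act on a common dense invariant domain $\mathcal D$, which contains the eigenvectors of $H$.

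**(B) Locality.** There is a covariant net of von Neumann algebras $\mathcal A(O)$, commuting with $Q$. The closure of $J(f)=\int f_\mu J^\mu$ is affiliated with $\mathcal A(O)$ when $f$ is supported in $O$. The algebra $\mathcal A(O)$ commutes with the algebras and fields of regions spacelike to $O$. The fields in any open region generate a dense subspace from $\Omega$ (the Reeh–Schlieder property).

**(C) Polynomial energy bounds.** For some integers $p,m$, and all $f$ supported in the Minkowski unit ball,

$$\|J(f)(1+P_0)^{-p}\|\le C\,\|f\|_{C^m}. \tag{2.1}$$

Assumption (B) says that bounded functions of the smeared current are local observables. Assumption (C) is the standard regularity condition for pointlike fields [16]. The values of $p$ and $m$ will not affect the exponent in (1.2).

Below, $a\lesssim b$ means $a\le Cb$, with $C$ independent of $Q$ and $d$. Such constants may depend on the theory and on the integer $M$ introduced in (2.4).

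### 2.2. The state

It suffices to prove (1.2) for the lowest dimension $d$ at a given charge $Q\ne0$. By (1.1), $d\ge1$. Choose one rotation multiplet of states $\psi$ with this dimension and charge. These states are primary. Let $\langle\cdot\rangle$ be the average expectation value over the multiplet, which is invariant under rotations and time translations.

All operators acting on $\psi$ will be neutral. They therefore produce states on which

$$h\equiv H-d\ge0 .$$

Let $L_a$, $a=1,\dots,4$, be the hermitian generators of the conformal Killing vectors

$$\cos t\,\nabla x_a-x_a\sin t\,\partial_t . \tag{2.2}$$

The combination $L_o=\sum_a o_aL_a$ generates the Minkowski dilatations about $(0,o)$. One has $L_a=\frac12(L_a^++L_a^-)$, where $L_a^\pm$ change $H$ by $\pm1$ and $[L_a^-,L_a^+]=2H$ for each $a$. Moreover $P_0$ is a linear combination of $H$ and $L_o^\pm$. Since $L_a^-\psi=0$,

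$$hL_a\psi=L_a\psi,\qquad \sum_a\langle L_a^2\rangle=2d,\qquad \|P_0^k\psi\|\lesssim d^{\,k}\quad\text{for each fixed }k . \tag{2.3}$$

### 2.3. Smeared charge densities

Fix an integer $M\ge1$, and set

$$\Lambda=d^{1/(2M)},\qquad \delta_j=\Lambda^j/d,\qquad j=0,\dots,M . \tag{2.4}$$

The lengths $\delta_j$ run from $1/d$ to $d^{-1/2}$. We take $d$ large enough that $\Lambda\ge2$ and $\delta_M$ is small.

Let $a_\delta(t)=\delta^{-1}a(t/\delta)$, where $a$ is a smooth even probability density supported in $[-1,1]$. Let $p_\delta(x,y)\propto a(\theta(x,y)/\delta)$ be normalized to a probability density on $S^3$. Write $w_\delta*$ for averaging with $a_\delta\,p_\delta$, and define

$$n^{(j)}_\xi=\delta_j^3\,\big(w_{\delta_j}*\cdots*w_{\delta_0}*J^0\big)(\xi). \tag{2.5}$$

This is the charge in a cell of size $\delta_j$. When $j$ is fixed we write $n_\xi$ and $\delta$, and abbreviate $n_x=n_{(0,x)}$. The family $n_\xi$ is covariant under rotations and time translations, and

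$$\int dx\,n_{(t,x)}=\delta^3Q,\qquad n^{(j+1)}=\Lambda^3\,w_{\delta_{j+1}}*n^{(j)} . \tag{2.6}$$

The test function of $n_\xi$ is supported in a diamond of radius $4\delta$ around $\xi$. Its $k$-th derivatives are $O(\delta^{-1-k})$, because they can be put on the widest factor in (2.5).

We call $X=\int\mu(d\xi)\,n^{(j)}_\xi$ a *density of level $j$* if $\mu$ is a real measure, supported in $O_1$, with total variation $O(1)$. For any fixed number $l$ of such densities, and $\Phi\in\mathcal D$,

$$\|X_1\cdots X_l\Phi\|\lesssim\|(1+\delta_jP_0)^{lp}\Phi\| . \tag{2.7}$$

To see this, note that commuting $P_0$ with $J(f)$ differentiates $f$. So (2.1) bounds $(1+P_0)^kJ(f)(1+P_0)^{-k-p}$ by $C_k\|f\|_{C^{m+k}}$. This bound is unchanged by Minkowski translations, and a dilatation replaces $P_0$ by $\delta_jP_0$. Multiplying the bounds and integrating over the measures gives (2.7).

The right side of (2.7) is $O(1)$ for $\Phi=\Omega$ at every level. By (2.3) it is also $O(1)$ for $\Phi=\psi$ at level $0$.

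The same estimate, for a single smearing of width $\sim1/d$, gives $|Q|\lesssim d^3$ for all $d\ge1$. In particular $Q$ is bounded when $d$ is bounded, so we only need to treat large $d$.

## 3. Forward scattering off the charged state

Couple a source to a neutral hermitian operator $A$. The absorptive part of its forward amplitude in the state $\psi$, at frequency $\omega>0$, is proportional to $\langle A\,\delta(h-\omega)A\rangle$. There is no emission term, since $\psi$ is the lightest state of its charge. Weighted integrals of the absorptive part are therefore commutators.

Explicitly, let $k(t)$ be real, odd and integrable, and let $\hat k(\omega)=\int dt\,k(t)\sin\omega t$. With $A(t)=e^{iHt}Ae^{-iHt}$, we have $\langle A(t)B\rangle=\langle Ae^{-iht}B\rangle$, and so

$$(A,B)_k\equiv\int dt\,k(t)\,\langle i[A(t),B]\rangle=2\,{\rm Re}\,\langle A\,\hat k(h)\,B\rangle . \tag{3.1}$$

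We call $k$ *positive* if $\hat k(\omega)\ge0$ for $\omega\ge0$. Then (3.1) is a positive semidefinite symmetric form. Our basic choice is

$$k_\delta(t)=\frac{{\rm sgn}\,t}{\delta}\Big(1-\frac{|t|}\delta\Big)_+,\qquad \hat k_\delta(\omega)=2\,\frac{\delta\omega-\sin\delta\omega}{(\delta\omega)^2}\asymp\frac{\delta\omega}{1+\delta^2\omega^2}. \tag{3.2}$$

Here $\asymp$ means that the ratio lies between two positive constants. Note that $\int|k_\delta|=1$.

Let $\Pi_1$ project onto $h=1$. For four neutral hermitian operators $V_a$, and $\delta\le1$, the Cauchy–Schwarz inequality and (2.3) give

$$\Big|\sum_a\langle i[L_a,V_a]\rangle\Big|^2\le8d\sum_a\langle V_a\Pi_1V_a\rangle\lesssim\frac d\delta\sum_a(V_a,V_a)_{k_\delta}. \tag{3.3}$$

We will use this inequality twice.

The first use is for the dipole moments $\rho_a=\int dx\,x_aJ^0(0,x)$, whose matrix elements between energy eigenstates are well defined. At $t=0$ the vector (2.2) is tangent to the sphere, and $J^0$ transforms as a density. Hence, up to an overall sign,

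$$\sum_ai[L_a,\rho_a]=\int dx\sum_a|\nabla x_a|^2J^0=3Q .$$

The recoil contribution to the absorption is thus bounded below:

$$W\equiv\sum_a\langle\rho_a\Pi_1\rho_a\rangle\ \ge\ \frac{9Q^2}{8d}. \tag{3.4}$$

For an upper bound, take $V_a=\int dx\,x_an_x$ at some level $j$. Smearing changes the dipole matrix elements at frequency one by a factor $1+O(\delta^2)$. Therefore $\Pi_1V_a\psi=\delta^3(1+O(\delta^2))\,\Pi_1\rho_a\psi$.

By (2.6), $\int dy\,(n_x,n_y)_{k_\delta}=0$. Using $x\cdot y=1-\frac12|x-y|^2$, we get

$$\sum_a(V_a,V_a)_{k_\delta}=-\frac12\int dx\,dy\,|x-y|^2\,(n_x,n_y)_{k_\delta}\lesssim\delta^5\,(n_o,n_o)_{k_\delta}.$$

In the last step, locality restricts the integral to $\theta(x,y)\le9\delta$, and positivity of the form gives $|(n_x,n_y)_{k_\delta}|\le(n_o,n_o)_{k_\delta}$. With the second inequality in (3.3), this yields

$$\frac{9Q^2}{8d}\le W\lesssim\delta^{-2}\,(n_o,n_o)_{k_\delta}\qquad\text{at every level}. \tag{3.5}$$

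At level $0$ the last factor is $O(1)$ by (2.7), which already gives $|Q|\lesssim d^{3/2}$. To reach (1.2) we must control it at the much longer distance $\delta_M=d^{-1/2}$.

## 4. The charged state at short distances

### 4.1. Bounded observables

We first show that the charged state resembles the vacuum at distances below $d^{-1/2}$. Fix $\nu\ge0$, and let

$$\sigma(r)=\sup\big\{|\langle B\rangle|:\ B=B^\dagger\in\mathcal A(O_r),\ \|B\|\le1,\ \|B\Omega\|\le\nu\big\}.$$

We claim that for each integer $s\ge0$, and $r$ less than a constant depending only on $s$,

$$\sigma(r)\le C_s\big[\nu+(d\,r^2)^{1-2^{-s}}\big], \tag{4.1}$$

with $C_s$ independent of $\nu$, $r$ and $d$.

Take $B$ as in the definition of $\sigma(r)$. Let $B^U$ be its image under a rotation $U$, and put $V_a=\int dU\,(Uo)_aB^U$, with normalized Haar measure. Rotation invariance gives

$$\langle i[L_o,B]\rangle=\sum_a\langle i[L_a,V_a]\rangle,$$

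$$\sum_a(V_a,V_a)_{k_r}=\int dU\,(o\cdot Uo)\int dt\,k_r(t)\,\langle i[B^U(t),B]\rangle .$$

The commutator vanishes unless $\theta(Uo,o)\le3r$, which is a set of measure $O(r^3)$. On that set, $\frac i2[B^U(t),B]$ is hermitian, lies in $\mathcal A(O_{5r})$, and has norm at most $1$. Its action on $\Omega$ has norm at most $\nu$. Its expectation value is therefore at most $\sigma(5r)$ in magnitude, and (3.3) gives

$$|\langle i[L_o,B]\rangle|^2\lesssim d\,r^2\,\sigma(5r). \tag{4.2}$$

Now shrink $B$ by a dilatation, $B_\lambda=e^{\pm i\lambda L_o}Be^{\mp i\lambda L_o}$. We choose the sign so that $B_\lambda\in\mathcal A(O_{r_\lambda})$, with $\tan(r_\lambda/2)=e^{-\lambda}\tan(r/2)$. Then $r_\lambda\le\min(r,2e^{-\lambda}r)$. The norms of $B_\lambda$ and $B_\lambda\Omega$ do not depend on $\lambda$. Applying (4.2) to $B_\lambda$,

$$\Big|\frac{d}{d\lambda}\langle B_\lambda\rangle\Big|\lesssim e^{-\lambda}\big(d\,r^2\sigma(5r)\big)^{1/2}. \tag{4.3}$$

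As $\lambda\to\infty$, $B_\lambda$ tends weakly to the number $\langle\Omega|B|\Omega\rangle$. This is the familiar absence of bounded observables at a point [17], and the argument is short. For polynomials $F,F'$ in the fields of a region spacelike to $O_r$,

$$\langle F\Omega|B_\lambda F'\Omega\rangle=\langle F'^\dagger F\Omega|e^{\pm i\lambda L_o}B\Omega\rangle .$$

The only vector invariant under the $sl(2)$ generated by $H$ and $L_o^\pm$ is $\Omega$. Hence $e^{\pm i\lambda L_o}$ tends weakly to $|\Omega\rangle\langle\Omega|$, by the decay of matrix coefficients [18]. The vectors $F\Omega$ are dense and the $B_\lambda$ are uniformly bounded, so the weak limit follows.

Integrating (4.3), and using $|\langle\Omega|B|\Omega\rangle|\le\nu$, we obtain

$$\sigma(r)\le\nu+C\big(d\,r^2\,\sigma(5r)\big)^{1/2}. \tag{4.4}$$

Since $\sigma\le1$, the claim (4.1) holds for $s=0$, and for every $s$ when $dr^2\ge1$. For $dr^2\le1$, insert (4.1) into the right side of (4.4) and use $(dr^2\nu)^{1/2}\le\nu+dr^2$. This gives (4.1) with $s+1$ in place of $s$, completing the induction.

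Call a quantity *negligible* if it is $O(d^{-K})$ for every $K$. Choose $s$ with $2^{-s}\le1/(2M)$. For $r\ge1/d$ we then have $(dr^2)^{-2^{-s}}\le\Lambda$. So (4.1) implies the following statement, which is the form we will use.

> Let $1/d\le r\le d^{-1/2}$. Let $B$ be hermitian and localized within $O(r)$ of $(0,o)$, with $\|B\|\lesssim\Lambda^c$ for a fixed $c$, and with $\|B\Omega\|$ negligible. Then
> $$|\langle B\rangle|\lesssim\Lambda^{c+1}\,d\,r^2 . \tag{4.5}$$

### 4.2. Truncated currents

The densities are unbounded, so (4.5) does not apply to them directly. For a density $X$, identified with its closure, let $\Pi_X$ be the spectral projection of $X^*X$ onto $[0,\Lambda^2]$. Set

$$\bar X=\Pi_XX\Pi_X .$$

The operators $X\Pi_X$, $(X\Pi_X)^*$ and $\bar X$ have norm at most $\Lambda$, and $\bar X$ is hermitian. By (B) they are localized in the same region as $X$.

For $\Phi\in\mathcal D$ we have $(X^*X)^K\Phi=X^{2K}\Phi$. The spectral theorem then gives, for all integers $K\ge1$,

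$$\|(1-\Pi_X)\Phi\|\le\Lambda^{-2K}\|X^{2K}\Phi\|,\qquad \|X(1-\Pi_X)\Phi\|\le\Lambda^{1-2K}\|X^{2K}\Phi\| . \tag{4.6}$$

This leads to the following *truncation rule*.

> Consider a product of a fixed number of factors $\Pi_X$, $X\Pi_X$, $(X\Pi_X)^*$ or $\bar X$, made from densities of one level. Its action on $\Omega$ changes negligibly when all the projections are erased. At level $0$ the same holds for its action on $\psi$.

To prove it, erase the projections one factor at a time, starting from the right. At each step, the factors to the left have total norm bounded by a fixed power of $\Lambda$. The factors to the right are untruncated, so (4.6) and (2.7) bound the change by an arbitrarily high power of $1/\Lambda$. Since $\Lambda$ is a fixed power of $d$, the change is negligible.

## 5. The sum rule, scale by scale

Truncated densities contribute at most $O(\Lambda^2)$ to $(n_o,n_o)_{k_\delta}$. The remaining contribution comes from rare, large fluctuations of the charge, whose size is not limited by (4.5). We control it using positivity and charge conservation.

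### 5.1. The contribution of large fluctuations

At each level, define

$$e(\xi,\xi')=\langle i[n_\xi,n_{\xi'}]\rangle-\langle i[\bar n_\xi,\bar n_{\xi'}]\rangle,\qquad E_k(x,y)=\int dt\,k(t)\,e\big((t,x),(0,y)\big).$$

For a measure $\mu$ on $S^3$, write $E_k(\mu,\mu)=\int\mu(dx)\mu(dy)E_k(x,y)$.

The function $e$ is antisymmetric, and invariant under rotations and time translations. So for odd $k$, the kernel $E_k$ is symmetric and rotation invariant. By locality, $E_{k_\delta}(x,y)=0$ for $\theta(x,y)>9\delta$.

The quantity to be bounded is

$$Y_j=E_{k_{\delta_j}}(o,o),\qquad\text{evaluated at level }j .$$

By the truncation rule for $\psi$, $Y_0$ is negligible. To go from level $j$ to level $j+1$, write $\delta=\delta_j$ and $R=\delta_{j+1}=\Lambda\delta$. We need three properties of $e$. In each case the error is the expectation value of a bounded local operator that nearly annihilates the vacuum.

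**Conservation.** We have

$$\Big|\int dy\,E_{k_\delta}(x,y)\Big|\lesssim\delta^3\,\Lambda^3\,d\,\delta^2 . \tag{5.1}$$

We may take $x=o$. The untruncated term vanishes by (2.6), because $Q$ commutes with $n$. The truncated term equals $-\delta^3\langle B\rangle$, where

$$B=\delta^{-3}\int dt\,k_\delta(t)\int_{\theta(o,y)\le9\delta}dy\ i[\bar n_{(t,o)},\bar n_y].$$

This operator has norm $O(\Lambda^2)$. Erasing the projections turns it into a commutator with $Q$, which is zero. So $B\Omega$ is negligible, and (4.5) gives (5.1).

**Positivity.** Let $r$ be $\delta$ or $R$. Let $k$ be positive, supported in $|t|\lesssim r$, with $\int|k|\lesssim1$. Let $\mu$ be a real measure of total variation $O(1)$, supported within $O(r)$ of $o$. Then

$$E_k(\mu,\mu)\ge-C\Lambda^3\,d\,r^2 . \tag{5.2}$$

To show this, define

$$X=\int\mu(dx)\,n_x,\qquad \tilde X=\int\mu(dx)\,\bar n_x,\qquad Z=\int dt\,k(t)X(t),\qquad G=\Pi_Z\tilde X\,\Pi_Z .$$

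Here $Z$ is a density of level $j$, and $G$ is bounded and hermitian. Because of the projections, $ZG=(Z\Pi_Z)\tilde X\Pi_Z$ is also bounded, with norm $O(\Lambda^2)$. We write $i[Z,G]$ for the bounded hermitian operator $iZG-i(ZG)^*$. Its expectation value is $(X,G)_k$.

Positivity of the absorptive part gives $(X-G,X-G)_k\ge0$. Therefore

$$E_k(\mu,\mu)=(X,X)_k-(\tilde X,\tilde X)_k\ \ge\ 2(X,G)_k-(G,G)_k-(\tilde X,\tilde X)_k=\langle B\rangle,$$

where

$$B=2i[Z,G]-\int dt\,k(t)\Big(i[G(t),G]+i[\tilde X(t),\tilde X]\Big).$$

This $B$ has norm $O(\Lambda^2)$, and is localized within $O(r)$ of $(0,o)$. Erasing all projections turns it into $2i[Z,X]-i[Z,X]-i[Z,X]=0$. So $B\Omega$ is negligible, and (4.5) gives (5.2).

**Change of level.** Let a prime denote level $j+1$. For $\xi,\xi'$ within $O(R)$ of $(0,o)$,

$$e'(\xi,\xi')=\Lambda^6\,\big((w_R\otimes w_R)*e\big)(\xi,\xi')+O(\Lambda^9\,d\,R^2). \tag{5.3}$$

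The untruncated terms on the two sides agree exactly, by (2.6). The difference of the truncated terms is $\langle B\rangle$, with

$$B=\Lambda^6\,i\big[(w_R*\bar n)_\xi,(w_R*\bar n)_{\xi'}\big]-i[\bar n'_\xi,\bar n'_{\xi'}].$$

This has norm $O(\Lambda^8)$. Apply the truncation rule at level $j$ to the first term, and at level $j+1$ to the second. On $\Omega$, both reduce to $i[n'_\xi,n'_{\xi'}]\Omega$ up to negligible errors. So (4.5) gives (5.3).

### 5.2. The recursion

Let $p(x)=p_R(o,x)$. Integrating (5.3) against $k_R$ gives

$$Y_{j+1}=\Lambda^6E_{k'}(p,p)+O(\Lambda^9dR^2),\qquad k'=k_R*a_R*a_R . \tag{5.4}$$

Here and below $E$ is evaluated at level $j$.

The Fourier transform of $a_R$ is real and at most one in magnitude. With (3.2), this implies $0\le\hat k'\le\hat k_R\le C_0\Lambda\,\hat k_\delta$ for $\omega\ge0$, where $C_0$ is a numerical constant. Thus $C_0k_\delta-\Lambda^{-1}k'$ is positive. Applying (5.2) to it, with $r=R$,

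$$E_{k'}(p,p)\le C_0\Lambda\,E_{k_\delta}(p,p)+C\Lambda^4dR^2 . \tag{5.5}$$

Next, symmetry of the kernel gives the identity

$$E_{k_\delta}(p,p)=\int dx\,p(x)^2\int dy\,E_{k_\delta}(x,y)-\frac12\int dx\,dy\,\big(p(x)-p(y)\big)^2E_{k_\delta}(x,y). \tag{5.6}$$

Since $\int p^2\lesssim R^{-3}$, the first term is $O(d\delta^2)$ by (5.1).

In the second term only $\theta(x,y)\le9\delta$ contributes. For such points, apply (5.2) with $r=\delta$ to the sum of unit point masses at $x$ and $y$, after rotating $x$ to $o$. This gives

$$-E_{k_\delta}(x,y)\le Y_j+C\Lambda^3d\,\delta^2 .$$

We also have $|\nabla p|\lesssim R^{-4}$, so

$$\int_{\theta(x,y)\le9\delta}dx\,dy\,\big(p(x)-p(y)\big)^2\lesssim\delta^2R^{-8}\cdot R^3\delta^3=\Lambda^{-5}.$$

Writing $Y_j^+=\max(Y_j,0)$, we conclude that

$$E_{k_\delta}(p,p)\le C\big(\Lambda^{-5}Y_j^++d\,\delta^2\big). \tag{5.7}$$

Combining (5.4), (5.5) and (5.7),

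$$Y_{j+1}^+\lesssim\Lambda^2\,Y_j^++\Lambda^{10}\,d\,\delta_{j+1}^2 . \tag{5.8}$$

The factor $\Lambda^2$ is exactly the growth of $\delta_j^2$ in one step. So the errors made at short distances are not amplified relative to $d\,\delta_j^2$. There are only $M$ steps, and $Y_0$ is negligible, so induction gives

$$Y_j^+\lesssim\Lambda^{10}\,d\,\delta_j^2,\qquad j=0,\dots,M . \tag{5.9}$$

### 5.3. The bound

At the last level $d\,\delta_M^2=1$. Adding back the truncated contribution,

$$(n_o,n_o)_{k_{\delta_M}}=Y_M+O(\Lambda^2)\lesssim\Lambda^{10}.$$

Inserting this into (3.5), with $\Lambda=d^{1/(2M)}$, gives the two-sided bound on the absorption

$$\frac{9Q^2}{8d}\ \le\ W\ \lesssim\ d^{\,1+5/M}. \tag{5.10}$$

Hence $|Q|\le C_M\,d^{\,1+5/(2M)}$ for large $d$. By the remark ending section 2, the same holds for all $d\ge1$, after increasing $C_M$. Since $M$ is arbitrary and $d\ge1$, this proves (1.2).

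## 6. Examples and extensions

### 6.1. The free scalar

The free complex scalar satisfies (A)–(C); for the energy bounds on Wick polynomials of the massless field, see [19]. The operator $\phi^Q$, with $Q>0$, has $d=Q$. So no exponent larger than one is possible in (1.2).

This example also checks the intermediate steps. The state $\psi$ has $Q$ quanta in the constant mode, which has frequency $1$. At $h=1$, the dipole $\rho_a$ moves one quantum to an $\ell=1$ mode, which has frequency $2$. The amplitude is

$$\sqrt Q\cdot\frac{1+2}{2\sqrt{1\cdot2}}\cdot\frac12 ,$$

where the last factor is the overlap of the spherical harmonics with $x_a$. Summing the squares over $a$ gives $W=9Q/8$. This saturates the lower bound in (5.10), and shows that the power of $d$ in the upper bound cannot be reduced below one.

In this state $\langle\phi^\dagger\phi\rangle\sim d$. The state therefore departs from the vacuum at distances of order $d^{-1/2}$, which is the scale appearing in (4.1).

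Linear growth is also found in interacting theories, for chiral operators that are nonzero on a moduli space, and more generally when a moduli space breaks the symmetry [8]. Its slope has no universal bound [13], so the constant in (1.2) must be allowed to depend on the theory.

### 6.2. Non-Abelian symmetries

Suppose that a compact connected group acts on the theory, and that its Cartan currents satisfy (A)–(C). Apply (1.2) to each of them. An operator in the representation with highest weight $\lambda$ then obeys

$$d\ge c_\epsilon\,|\lambda|^{1-\epsilon}.$$

In particular, the quadratic Casimir of any representation occurring at dimension $d$ is $O(d^{2+\epsilon})$.

## 7. Summary

We have supplemented the unitarity bounds of [1,2] with a bound that depends on global charges:

1. In a 4d CFT satisfying (A)–(C), every operator of charge $Q$ has $d\ge c_\epsilon|Q|^{1-\epsilon}$. Equivalently, $\liminf_{|Q|\to\infty}\log d(Q)/\log|Q|\ge1$, and the value $1$ is attained. No large charge phase can have an exponent below one.

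2. The bound comes from positivity of forward scattering in the charged state. The Ward identity gives the lower bound on the absorption in (5.10), and locality and charge conservation give the upper bound.

3. The lightest state of a given charge resembles the vacuum at distances below $d^{-1/2}$, in the sense of (4.1). This estimate does not use assumption (C).

We have not proved the endpoint inequality $d\ge c|Q|$, because the constants in section 5 grow with $M$. Nor have we derived (B) and (C) from the axioms of the Euclidean bootstrap. Finally, (1.2) does not improve on (1.1) when the spin is much larger than the charge. It would be interesting to know whether the twist $d-j_1-j_2$ obeys a similar bound.
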